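\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\CP{\mathbb{CP}}
\newcommand\cE{\mathcal{E}}
\newcommand\cP{\mathcal{P}}
\newcommand\cV{\mathcal{V}}
\newcommand\sd{\mathsf{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\av}{av}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\textbf{Manifolds with Euclidean Heat Kernel Bounds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Heat kernel, rigidity, conjugate points, asymptotic cone, symplectic volume.}

\begin{abstract}
Chen and Hassell found a large class of manifolds whose heat kernel is comparable to that of hyperbolic space, and asked whether the same can happen for Euclidean space. We show that Euclidean space is isolated: a complete manifold of any dimension whose heat kernel is within five per cent of $(4\pi t)^{-n/2}e^{-d^2/4t}$ is isometric to $\RR^n$. Among simply connected manifolds without conjugate points, comparability with arbitrary constants forces flatness if $n\le4$ or if the manifold is asymptotically conic. Non-flat examples with non-trivial topology exist in every dimension $n\geq2$.

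The rigidity comes from a non-compact analogue of the Hopf and Blaschke theorems. It shows, for instance, that a complete manifold whose exponential maps are uniformly bi-Lipschitz is Euclidean. No curvature bound, symmetry or model at infinity is assumed. The proof computes the symplectic volume of a circle action on the space of lines in a possibly singular asymptotic cone.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold of dimension $n\ge2$, with distance $d$ and positive Laplacian $\Delta$, and let $H(t,x,y)$ be the kernel of $e^{-t\Delta}$. On $\RR^n$ this kernel is $G(t,d(x,y))$, where
\[
G(t,r)=(4\pi t)^{-n/2}e^{-r^2/4t}.
\]
Two-sided Gaussian bounds in which the constant $4$ is allowed to change, such as those of Li--Yau \cite{LY}, hold on a great variety of manifolds. Our subject is the estimate in which it is not:
\begin{equation}\label{EB}
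c_0\,G(t,d(x,y))\le H(t,x,y)\le C_0\,G(t,d(x,y)),\qquad t>0,\quad x,y\in M,
\end{equation}
with $0<c_0\le C_0<\infty$. The hyperbolic version of \eqref{EB} is flexible. Building on the estimates of Davies--Mandouvalos \cite{DM}, Chen and Hassell \cite{CH} proved

\begin{theorem}[Chen--Hassell]
On an asymptotically hyperbolic Cartan--Hadamard manifold with no eigenvalues and no resonance at the bottom of the spectrum, the heat kernel is comparable to the hyperbolic one, uniformly in time and distance.
\end{theorem}

They then asked whether \eqref{EB} can hold for a non-flat asymptotically Euclidean metric on $\RR^n$, and whether it can hold on any manifold other than $\RR^n$. For the second question they expected asymptotically conic Cartan--Hadamard manifolds to give examples. In the direction of rigidity, Carron and Tewodrose \cite{CT} proved the following, even for Dirichlet spaces.

\begin{theorem}[Carron--Tewodrose]
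If $H(t,x,y)=G(t,d(x,y))$ identically, then $M$ is isometric to $\RR^n$. If \eqref{EB} holds with $c_0,C_0$ sufficiently close to $1$, depending on $n$ and $\varepsilon$, then every ball of radius $r$ is within Gromov--Hausdorff distance $\varepsilon r$ of a Euclidean ball.
\end{theorem}

Our first result is that an approximate equality already forces exact flatness, with a tolerance that does not depend on the dimension.

\begin{theorem}[Gap theorem]\label{thm:gap}
If \eqref{EB} holds with $C_0<2^{1/6}c_0$, then $M$ is isometric to $\RR^n$. In particular this is so if $0.95\,G\le H\le1.05\,G$.
\end{theorem}

For arbitrary constants we have the next theorem. We call $M$ asymptotically conic if the complement of a compact set is $(1,\infty)\times N$, with $N$ closed, and the rescaled metrics converge in $C^\infty_{\rm loc}$ to a cone $dr^2+r^2g_N$.

\begin{theorem}\label{thm:large}
Assume \eqref{EB}. Assume also that $M$ is simply connected without conjugate points, or that $C_0<2c_0$. Then $M$ is isometric to $\RR^n$ in each of the following cases:
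\begin{itemize}
\item[(a)] $n\le4$;
\item[(b)] $M$ is asymptotically conic;
\item[(c)] $M$ has non-positive sectional curvature.
\end{itemize}
Moreover, the only simply connected surface satisfying \eqref{EB} is the Euclidean plane.
\end{theorem}

So the examples proposed in \cite{CH} never work. The second question nevertheless has a positive answer, and some restriction on the constants in Theorem~\ref{thm:gap} is necessary.

\begin{theorem}\label{thm:ex}
There is a non-flat complete metric of non-positive curvature on the open M\"obius band which satisfies \eqref{EB}. So does its product with $\RR^{n-2}$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:large} answers the first question of \cite{CH} negatively if $n=2$, if there are no conjugate points, or if $C_0<2c_0$. We do not settle the remaining case. Nor do we know whether (a) holds for $n\ge5$; see Section~\ref{sec:open}.
\end{remark}

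The rigidity statements rest on a theorem about geodesics. A complete manifold has no cut points exactly when it is simply connected and has no conjugate points. Let $\Theta(x,y)$ denote the Jacobian of $\exp_x$ at $\exp_x^{-1}y$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $M$ be complete and without cut points, and suppose that $\sup\Theta\le\kappa\inf\Theta$ for some $\kappa<\infty$. Then $M$ is isometric to $\RR^n$ provided that one of the following holds:
\begin{itemize}
\item[(i)] $\kappa^3<2$;
\item[(ii)] $n\le4$;
\item[(iii)] the maps $\exp_x:T_xM\to M$ are bi-Lipschitz, uniformly in $x$.
\end{itemize}
\end{theorem}

In case (iii) the other hypotheses are automatic. Thus a manifold on which geodesics diverge linearly, with two-sided bounds, is Euclidean.

The rigidity theory of manifolds without conjugate points begins with the theorem of Hopf \cite{Ho} and Burago--Ivanov \cite{BI} that such tori are flat. For non-compact surfaces, Burns--Knieper \cite{BK} treated a strong form of the parallel axiom, and Bangert--Emmerich \cite{BE} proved a sharp area growth theorem. Recently Chen--Ge \cite{CG} and Ge \cite{Ge} settled the planar parallel postulate and the Burns--Knieper conjecture, by combining \cite{BE} with an asymptotic cone. For $n=2$, Theorem~\ref{thm:main} is close to these works. They rely on the Gauss--Bonnet formula. The higher dimensional results that we know assume a compact quotient, as in Croke \cite{Cr92}, or a Euclidean end, as in Croke \cite{Cr91} and Guillarmou--Mazzucchelli--Tzou \cite{GMT}.

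Our proof has the same two halves as the proof of the Blaschke conjecture for spheres \cite{Be,We,Ya}. An inequality shows that the volume growth is at least Euclidean, with equality only for $\RR^n$. It also shows that a blow-down of $M$ is a metric cone. A topological computation then shows that the volume growth is exactly Euclidean. Here we follow the idea of Weinstein \cite{We}, that a circle action determines the symplectic volume. The difficulty is that our circle action exists only on the lines of the limit cone, which has no smooth structure, whereas the symplectic form exists only on the approximating manifolds. We connect the two by approximating the Liouville form by invariant forms on finite dimensional spaces.

The paper is arranged as follows. Section~\ref{sec:jac} passes from the heat kernel to $\Theta$, and from $\Theta$ to Jacobi fields. Section~\ref{sec:low} gives the lower bound on volume, Section~\ref{sec:cone} constructs the cone, and Section~\ref{sec:up} gives the upper bound. The rigidity theorems are deduced in Section~\ref{sec:proofs}, and the example is treated in Section~\ref{sec:ex}. We end with some open problems.

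\section{Analysis on manifolds without cut points}\label{sec:jac}

We use the heat kernel only through Molchanov's formula \cite{Mo}; see \cite{BBN} for a treatment on complete manifolds. If $x$ and $y$ are joined by finitely many minimizing geodesics, none with conjugate endpoints, and $\Theta_i$ are the corresponding Jacobians, then
\[
\lim_{t\to0}H(t,x,y)/G(t,d(x,y))=\sum_i\Theta_i^{-1/2}.
\]

\begin{lemma}\label{lem:heat}
If \eqref{EB} holds, then $C_0^{-2}\le\Theta\le c_0^{-2}$ off the cut locus, and no minimizing geodesic has conjugate endpoints. If $C_0<2c_0$, there are no cut points.
\end{lemma}

\begin{proof}
The first claim is the formula with one term. It prevents $\Theta$ from tending to zero along a minimizing geodesic, which gives the second. At a cut point there are therefore finitely many minimizers, and at least two. Each contributes at least $c_0$, so $2c_0\le C_0$.
\end{proof}

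\emph{In the rest of this section and in Sections~\ref{sec:low}--\ref{sec:up}, $M$ satisfies the hypotheses of Theorem~\ref{thm:main}.} These hypotheses, and the constants in our estimates, are unchanged by scaling the metric. Since $\Theta(x,x)=1$, we have $\kappa^{-1}\le\Theta\le\kappa$, and balls of radius $r$ have volume comparable to $r^n$. All geodesics minimize, so Croke's isoperimetric inequality \cite{Cr80} gives
\begin{equation}\label{sob}
\|g\|_{L^{n/(n-1)}}\le C\|\nabla g\|_{L^1}
\end{equation}
for compactly supported Lipschitz functions $g$.

Let $P\cong TM$ be the space of geodesics $t\mapsto\gamma_t$, $t\in\RR$, of any constant speed. Its tangent vectors are Jacobi fields. It carries the Liouville form $\lambda(J)=\langle\dot\gamma_0,J(0)\rangle$, the symplectic form $\omega=d\lambda$, and the measure $\mu=|\omega^n|/n!$. For $s\neq t$, the map $\gamma\mapsto(\gamma_s,\gamma_t)$ is a diffeomorphism onto $M\times M$, and
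\begin{equation}\label{liou}
d\mu=|t-s|^{-n}\,\Theta^{-1}\,d\vol\times d\vol .
\end{equation}

\subsection*{Jacobi fields}
Fix $\gamma$ and a parallel orthonormal frame along it. Let $A(s,t)$ be the $n\times n$ Jacobi tensor with $A(s,s)=0$ and $\partial_tA(s,s)=I$. Green's stable tensor \cite{Gr,Eb} is $D(t)=\lim_{T\to\infty}A(T,t)A(T,0)^{-1}$. It is invertible, and with $W=(D^TD)^{-1}$ we have
\[
A(s,t)=D(t)\Big(\int_s^tW\Big)D(s)^T.
\]
Since $\det A(s,t)=(t-s)^n\Theta(\gamma_s,\gamma_t)$, the definition of $D$ gives $\det D(s)\le\kappa\det D(t)$ for all $s,t$. Write $\av_I$ for the average over an interval $I$, and $W_I=\av_IW$. Taking determinants in the last display, we obtain
\begin{equation}\label{Ainf}
\det W_I\le Q\inf_t\det W(t),\qquad Q=\kappa^3 .
\end{equation}

\begin{lemma}\label{lem:Lp}
There are $p>1$ and $C$ such that $(\av_I|Da|^p)^{1/p}\le C|W_I^{-1/2}a|$ for all $\gamma$, $I$ and $a\in\RR^n$.
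\end{lemma}

\begin{proof}
In case (iii), $D$ and $D^{-1}$ are bounded and there is nothing to prove. For the other cases take $a$ to be the first vector of an orthonormal basis. The determinant of a positive matrix is the product of the determinants of a principal block and of its Schur complement. Blocks are linear in the matrix, Schur complements are concave, and $\log\det$ is increasing and concave. Hence \eqref{Ainf} and Jensen's inequality give, for $w=\langle Wa,a\rangle$ and $e^{-g}=|Da|^{-2}=\langle W^{-1}a,a\rangle^{-1}$,
\begin{equation}\label{scalar}
\av_Iw\le Q\,e^{\av_I\log w},\qquad
\av_Ie^{-g}\le|W_I^{-1/2}a|^{-2}\le Q\,e^{-\av_Ig}.
\end{equation}

\emph{Case (i).} We use the rising sun proof of the John--Nirenberg inequality, as in \cite{Ko}. Subtract from $g$ its average over $I$, and put $N(s)=\int_I(g-s)_+$. For $s\ge0$ there are disjoint intervals $I_k\subset I$ on which $g$ has average $s$, with $g\le s$ almost everywhere outside them. Using $y_+\le e^{y-1}$ and \eqref{scalar} on each $I_k$,
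\[
N(s)=\sum_k\int_{I_k}(s-g)_+\le\frac Qe\sum_k|I_k|,\qquad N(s-Q)\ge Q\sum_k|I_k|.
\]
Thus $N(s)\le e^{-1}N(s-Q)$ and $N(0)\le C|I|$, so $N(s)\le Ce^{-s/Q}|I|$. It follows that $\av_Ie^{pg/2}\le C$ for $1<p<2/Q$. With the last inequality in \eqref{scalar}, this is the claim.

\emph{Case (ii).} The first inequality in \eqref{scalar} says that $w$ is an $A_\infty$ weight. Such a weight satisfies $(\av_Iw^p)^{1/p}\le C\av_Iw$ for some $p>1$, where $p$ and $C$ depend only on $Q$ \cite{Hr}. So $B=W_I^{-1/2}WW_I^{-1/2}$ has $\av_I\|B\|^p\le C$. In the direction of $\dot\gamma$ the matrix $B$ equals $1$. Its normal block has size at most three and determinant at least $1/Q$. Hence $\|B^{-1}\|^{1/2}\le C(1+\|B\|)$. Finally, $|Da|\le\|B^{-1}\|^{1/2}|W_I^{-1/2}a|$.
\end{proof}

This is the only place where (i)--(iii) are used. Fix $1<q<p$, write $\langle t\rangle=(1+t^2)^{1/2}$, and define a norm on Jacobi fields and a metric on $P$ by
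\[
\|J\|^q=\int_\RR\frac{|J(t)|^q}{\langle t\rangle^q}\frac{dt}{\pi\langle t\rangle^2},\qquad
\sd(\gamma,\sigma)=\int_\RR\frac{d(\gamma_t,\sigma_t)}{\langle t\rangle}\frac{dt}{\pi\langle t\rangle^2}.
\]
Covectors on $P$ are measured in the dual norm.

\begin{proposition}\label{prop:basis}
Along every geodesic there is a symplectic basis of Jacobi fields of norm at most $C$. Moreover
\begin{equation}\label{vert}
\int_1^2\sup_{J(0)=0,\ J\ne0}\frac{\|J\|}{|J(t)|}\,dt\le C .
\end{equation}
\end{proposition}

\begin{proof}
Multiply $D$ on the right by a constant matrix so that $W_{[-1,1]}=I$. This preserves \eqref{Ainf} and Lemma~\ref{lem:Lp}. Put $S(t)=\int_0^tW$ and $W_T=W_{[-T,T]}\geq T^{-1}I$, for $T\ge1$. The fields $De_i$, $DSe_i$ form a symplectic basis.

Since $|a|^2\le|Da|\langle Wa,a\rangle^{1/2}$, we have $\av_{[-1,1]}|Da|\ge c|a|$. Lemma~\ref{lem:Lp} on $[-T,T]$ then gives $|a|\le CT^{1/p}|W_T^{-1/2}a|$, that is, $\|W_T^{1/2}\|\le CT^{1/p}$. Also $\|W_T^{-1/2}S(t)W_T^{-1/2}\|\le2T$ for $|t|\le T$. By Lemma~\ref{lem:Lp} again, each basis field has $L^p$ average at most $CT^{1+1/p}$ on $[-T,T]$. So the range $|t|\sim T$ contributes $CT^{q/p-1}$ to $\|J\|^q$, and this is summable over dyadic $T$.

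If $J(0)=0$, then $J=DSb$ and $\|J\|\le C|b|\le C\|S(t)^{-1}\|\,\|W(t)\|^{1/2}|J(t)|$. We have $S(1)\le2I$, and $\det S(1)\ge Q^{-1}$ by \eqref{Ainf}. Thus $S(t)\ge cI$ for $t\ge1$. As $\|W_2\|\le C$, \eqref{vert} follows.
\end{proof}

Evaluating on this basis, we get for any covectors $\zeta_i$
\begin{equation}\label{wedge}
|\zeta_1\wedge\dots\wedge\zeta_{2k}\wedge\omega^{n-k}|\le C|\zeta_1|\cdots|\zeta_{2k}|\,d\mu .
\end{equation}
The initial data of the basis are locally bounded on $P$, and hence so is the dual basis. Therefore $\|\cdot\|$ is locally bounded on $TP$, and $\sd$-Lipschitz functions are locally Lipschitz in the usual sense, with bounded differential in our norm.

\section{Lower bound on the volume}\label{sec:low}

Fix $o\in M$, and put $r=d(o,\cdot)$ and $Y=\nabla(r^2/2)$. For a unit vector $v$, with geodesic $\gamma$, let $b(v)=\lim_{t\to\infty}(t-r(\gamma_t))$. Then $|b|\le r$, and $b$ has derivative $1$ along the geodesic flow. In $\RR^n$ we have $b=\langle Y,v\rangle$. We measure the failure of this identity by a calibration in the sense of Weierstrass.

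\begin{proposition}\label{prop:mono}
There is a bounded positive function $F(s)=O(s^{-n-1})$, depending only on $n$, such that $\cV(R)=R^{-n}\int_MF(r/R)\,d\vol$ is bounded, $\cV(0+)=1$, and
\begin{equation}\label{mono}
R\cV'(R)\ge cR^{-n-2}\int_{SM}e^{-r^2/R^2}\big(\langle Y,v\rangle-b(v)\big)^2 .
\end{equation}
In particular $\cV(\infty)\ge1$. If $\cV(\infty)=1$, then $M$ is isometric to $\RR^n$.
\end{proposition}

\begin{proof}
Let $\Phi(y)=2y\int_0^ye^{s^2}ds-e^{y^2}$. Then $\Phi''=2e^{y^2}\ge2$ and $\Phi=y\Phi'-\Phi''/2$. Along a unit speed geodesic put $y=\langle Y,\dot\gamma\rangle=r\dot r$. Expanding $\Phi$ about $b$ gives
\[
e^{-r^2}\Phi(y)\ge e^{-r^2}(y-b)^2-\frac12\frac d{dt}\Big(e^{-r^2}\Phi'(b)\Big).
\]
Since $|b|\le r$ and $e^{-b^2}\Phi'(b)\to0$ as $|b|\to\infty$, the last term has integral zero over $\RR$. The function $b$ splits $SM$, with its Liouville measure, as the product of $\{b=0\}$ and $\RR$. Therefore
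\begin{equation}\label{kineq}
\int_Mk(r)\,d\vol\ge c\int_{SM}e^{-r^2}(\langle Y,v\rangle-b)^2,\qquad
k(s)=e^{-s^2}\av_{v\in S^{n-1}}\Phi(sv_1).
\end{equation}
The integrals converge, because $|\Phi(y)|\le Ce^{y^2}/(1+y^2)$ gives $k(s)=O(s^{-n-1})$.

In $\RR^n$ the pointwise inequality is an equality, so $\int_0^\infty k(s)s^{n-1}ds=0$. The function $e^{s^2}k(s)$ increases from $-1$, so $k$ changes sign once. Hence $F(s)=s^{-n}\int_s^\infty k(u)u^{n-1}du$ is positive, bounded and $O(s^{-n-1})$, and $-nF-sF'=k$. Normalize $F$ to have integral $1$ on $\RR^n$. Then \eqref{mono} is \eqref{kineq} for the metric scaled by $R^{-2}$. The boundedness of $\cV$ and its value at $0$ follow from $\Theta\le\kappa$ and dominated convergence.

If $\cV$ is constant, then $\langle Y,v\rangle=b$ almost everywhere. Differentiating along geodesics shows that the Hessian of $r^2/2$ is the metric. So the metric is homogeneous in normal coordinates, and hence Euclidean.
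\end{proof}

Since $\cV$ is bounded, we can choose $R_j\to\infty$ with $R_j\cV'(R_j)\to0$. Let $M_j$ be $M$ with distance $d/R_j$, and $P_j$, $\mu_j$ its space of geodesics and Liouville measure. We often omit the index $j$ from $r$, $Y$ and similar objects. By \eqref{mono},
\begin{equation}\label{defect}
\int_{SM_j}e^{-r^2}(\langle Y,v\rangle-b)^2\longrightarrow0 .
\end{equation}

\section{The cone at infinity}\label{sec:cone}

The volume bounds allow us to pass to a subsequence along which $(M_j,o)$ converges to a proper metric space $(X,o)$ in the pointed Gromov--Hausdorff sense. Let $\cP$ be the space of all maps $\gamma:\RR\to X$ for which $d(\gamma_s,\gamma_t)$ is a constant multiple of $|s-t|$. We call the constant $|\dot\gamma|$. Our first task is to show that these lines do not branch. This takes two volume estimates on $M$.

\subsection*{Two volume estimates}
The first is a density lemma of De Giorgi type.

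\begin{lemma}\label{lem:dens}
Let $x\in M$ and $\gamma^v_t=\exp_x(tv)$. Let $f$ be smooth on $[1,2]\times M$, and suppose that
\[
\frac d{dt}f(t,\gamma_t^v)=\pm\tfrac12|\nabla f|^2(t,\gamma^v_t)
\]
for all $t,v$, with a fixed sign. If $f(t,\gamma^w_t)<\varepsilon^2$ on $[1,2]$ for some $w$, then the set of $v\in T_xM$ with $\sd(\gamma^v,\gamma^w)<\varepsilon$ and $\min_tf(t,\gamma^v_t)<2\varepsilon^2$ has measure at least $c\varepsilon^n$.
\end{lemma}

\begin{proof}
We treat the plus sign; for the other, replace $t_k$ by $3-t_k$ below. Put $t_k=2-2^{-k}$ and $a_k=1+2^{-k}$. Let $m_k$ be the measure of
\[
E_k=\{v:\ \sd(\gamma^v,\gamma^w)<a_k\varepsilon/2,\ f(t_k,\gamma^v_{t_k})<a_k\varepsilon^2\}.
\]
Let $\phi$ be the piecewise linear cutoff equal to $1$ below $a_{k+1}$ and $0$ above $a_k$. For $t_k\le t\le t_{k+1}$ put
\[
g_t(v)=\phi\big(2\sd(\gamma^v,\gamma^w)/\varepsilon\big)\,\phi\big(f(t,\gamma^v_t)/\varepsilon^2\big).
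\]
As $f$ increases along $\gamma^v$, this is $1$ on $E_{k+1}$ and $0$ off $E_k$. Regard it as a function of the point $\gamma^v_t$, which distorts volume by a bounded factor. Then \eqref{sob} gives $m_{k+1}^{1-1/n}\le C\int_{E_k}|\nabla g_t|\,dv$.

For fixed $v$, integrate over $t\in[t_k,t_{k+1}]$. The gradient of the first factor contributes at most $C2^k/\varepsilon$, by \eqref{vert}. That of the second contributes at most $C/\varepsilon$, by Cauchy--Schwarz and the equation for $f$. Averaging in $t$ therefore gives $m_{k+1}^{1-1/n}\le C4^km_k/\varepsilon$. If $m_0\le c\varepsilon^n$ with $c$ small, this forces $m_k\to0$. But all the $E_k$ contain a fixed neighbourhood of $w$.
\end{proof}

\begin{corollary}\label{cor:dens}
\emph{(a)} Every $\sd$-ball of radius $\varepsilon$ in $P$ has measure at least $c\varepsilon^{2n}$.

\emph{(b)} If $\gamma\in P$ and $0<2\tau<T$, then
\[
\vol\Big\{z:\frac{d(\gamma_0,z)^2}{2\tau}+\frac{d(z,\gamma_T)^2}{2(T-\tau)}<\frac{T|\dot\gamma|^2}2+1\Big\}\ge c\tau^{n/2}.
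\]
\end{corollary}

\begin{proof}
For (a), apply the lemma with $f=0$, first varying $\gamma_1$ with $\gamma_0$ fixed, and then varying $\gamma_0$ with $\gamma_1$ fixed. The change of time $t\mapsto1-t$ alters $\sd$ by a bounded factor. Now use \eqref{liou}. For (b), rescale time by $\tau$ and apply the lemma with $2\varepsilon^2=\tau$ to
\[
f=\frac{d(\gamma_0,z)^2}{2t}+\frac{d(z,\gamma_T)^2}{2(T-t)}-\frac{T|\dot\gamma|^2}2 .
\]
The Hamilton--Jacobi equations for the first two terms give the required equation, with the plus sign.
\end{proof}

For the second estimate, fix $\gamma\in P$ and put $u(t,z)=d(\gamma_0,z)^2/2t$. Define the \emph{cost} of a path $\sigma$ on $[s,t]\subset(0,\infty)$ to be
\[
\int_s^t\tfrac12|\dot\sigma-\nabla u|^2=\int_s^t\tfrac12|\dot\sigma|^2-u(t,\sigma_t)+u(s,\sigma_s).
\]
Geodesics minimize cost, and those which are at $\gamma_0$ at time $0$ have cost zero. For $0<\ell<1$ and $1\le t\le2$, the least cost from $(\ell,\gamma_\ell)$ to $(t,z)$ is
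\begin{equation}\label{fl}
f_\ell(t,z)=\frac{\ell|\dot\gamma|^2}2+\frac{d(\gamma_\ell,z)^2}{2(t-\ell)}-\frac{d(\gamma_0,z)^2}{2t}
\ge\frac{\ell\big(d(\gamma_\ell,z)-(t-\ell)|\dot\gamma|\big)^2}{2t(t-\ell)} .
\end{equation}
It satisfies the equation of Lemma~\ref{lem:dens} with $x=\gamma_0$ and the minus sign. The function $f_\ell(t,\cdot)$ is proper, and its only critical point is $\gamma_t$. Hence its sublevel sets are connected.

\begin{lemma}\label{lem:upper}
For all $\delta>0$, $V(\ell,\delta):=\vol\{f_\ell(2,\cdot)<\delta\}\le C_\ell\,\delta^{n/2}$, uniformly in $\gamma$.
\end{lemma}

\begin{proof}
Write $V=V(\ell,\delta)$. Choose $N$ equally spaced times $s$ in $[5\ell/8,2\ell/3]$. By Corollary~\ref{cor:dens}(b), for each $s$ there is a set $B_s$ of volume exactly $c\ell^{n/2}$ such that one can go from $(\ell/2,\gamma_{\ell/2})$ to $(\ell,\gamma_\ell)$ at cost less than $1$ through any point of $\{s\}\times B_s$. Let
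\[
\mathcal G_s=\{\sigma\in P:\sigma_s\in B_s,\ f_\ell(2,\sigma_2)<\delta\}.
\]
By \eqref{liou}, $\mu(\mathcal G_s)\ge c\ell^{n/2}V$. For $s\ne s'$, \eqref{liou} at the times $s,s'$ gives $\mu(\mathcal G_s\cap\mathcal G_{s'})\le CN^n$. Take $N$ to be the integer part of a small multiple of $(\ell^{n/2}V)^\beta$, where $\beta=1/(n+1)$, or $N=1$ if this is zero. Then the union $\mathcal G$ of the $\mathcal G_s$ has measure at least $c(\ell^{n/2}V)^{1+\beta}$.

If $\sigma\in\mathcal G_s$, the path which goes geodesically from $\gamma_{\ell/2}$ to $\sigma_s$ and then follows $\sigma$ until time $2$ has cost less than $\delta+1$. So $f_{\ell/2}(t,\sigma_t)<\delta+1$ on $[1,2]$, and $|\dot\sigma-\nabla u|^2\le4(\delta+1)$ for at least half of these times. Since $f_{\ell/2}$ decreases along geodesics from $\gamma_0$, its sublevel sets at time $t\in[1,2]$ have volume at most a constant times those at time $2$. As the geodesic flow preserves $\mu$, averaging over $t$ yields
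\[
c(\ell^{n/2}V)^{1+\beta}\le\mu(\mathcal G)\le C(\delta+1)^{n/2}\,V(\ell/2,\delta+1).
\]
Thus $V_k=V(2^{-k}\ell,k+1)$ satisfies $V_{k+1}\ge C_\ell^{-k-1}V_k^{1+\beta}$. By \eqref{fl}, $V_k$ grows at most exponentially in $k$. Consequently $\log V_0\le\sum_{k\geq0}(k+1)(1+\beta)^{-k-1}\log C_\ell$. This is the case $\delta=1$, and the general case follows by scaling the metric.
\end{proof}

\subsection*{Lines in the limit}

\begin{proposition}\label{prop:uniq}
For all $x,y\in X$ there is exactly one $\gamma\in\cP$ with $\gamma_0=x$ and $\gamma_1=y$. If $\gamma^j\in P_j$, $\gamma_0^j\to x$ and $\gamma^j_1\to y$, then $\gamma^j\to\gamma$ locally uniformly.
\end{proposition}

\begin{proof}
Let $\gamma$ be the limit of a subsequence of geodesics $\gamma^j$. Define $f_\ell$ on $X$ by \eqref{fl}, and let $Z$ be the zero set of $f_\ell(1,\cdot)$. It is compact and contains $\gamma_1$. It is connected, because for small $\delta$ and large $j$ the connected set $\{f^j_\ell(1,\cdot)<\delta\}$ is Hausdorff close to it.

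Suppose that $Z$ contains $N$ distinct points. Join $\gamma^j_0$, in unit time, to approximations of them. These $N$ geodesics are at mutual $\sd$-distance more than $2\varepsilon$, for some $\varepsilon>0$ independent of large $j$. Along them $f^j_\ell<\varepsilon^2$ on $[1,2]$ for large $j$. Lemmas~\ref{lem:dens} and \ref{lem:upper} give $Nc\varepsilon^n\le C_\ell\varepsilon^n$. So $Z$ is finite, and being connected it equals $\{\gamma_1\}$.

Hence any $\sigma\in\cP$ that agrees with $\gamma$ at the times $0$ and $\ell$ also agrees with it at time $1$. Affine changes of time, including reversals, now show that agreement at two times implies agreement at all times. Existence and convergence follow from Arzel\`a--Ascoli.
\end{proof}

In particular $\cP$ is homeomorphic to $X\times X$. For $a\in\RR$ and $x$ in $M_j$ or $X$, let $ax=\gamma_a$, where $\gamma_0=o$ and $\gamma_1=x$. By the proposition these dilations on $M_j$ converge to those on $X$. Write $|x|=r(x)$ and
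\[
h(x,y)=\tfrac12\big(|x|^2+|y|^2-d(x,y)^2\big).
\]
On $M_j$, $\nabla h$ will always mean the gradient in $y$. The next proof passes from an integral identity to a cone, in the spirit of Cheeger--Colding \cite{CC}.

\begin{proposition}\label{prop:cone}
On $X$ we have $h(x,ay)=ah(x,y)$ for all $a\in\RR$. On $M_j$, for any fixed $a\in\RR$ and $R$, and uniformly for $x,x'\in B_R=B(o,R)$,
\begin{align}
\int_{B_R}|\nabla h(x,y)-\nabla h(x',y)|^2\,dy&\le C_R\,d(x,x'),\label{g1}\\
\int_{B_R}|\nabla h(ax,y)-a\nabla h(x,y)|^2\,dy&\longrightarrow0 .\label{g2}
\end{align}
\end{proposition}

\begin{proof}
Along a unit speed ray from $x$, the distance functions $d_x,d_{x'}$ satisfy
\[
\int|\nabla d_x-\nabla d_{x'}|^2=2\int(1-\dot d_{x'})\le4d(x,x').
\]
Integration in polar coordinates gives \eqref{g1}.

Put $\mathcal R(x,y)=\langle Y,\nabla h\rangle-h$. Let $\gamma$ join $x$ to $y$ in unit time, and let $e(t)=\langle Y,\dot\gamma_t\rangle-|\dot\gamma|\,b(\dot\gamma_t/|\dot\gamma|)$. The subtracted term has derivative $|\dot\gamma|^2$, and a direct computation gives $\mathcal R=\int_0^1e(t)\,dt-e(1)$. By \eqref{defect} and \eqref{liou}, $\mathcal R\to0$ in $L^1$ on bounded subsets of $M_j\times M_j$. Averaging over a small ball and using \eqref{g1}, we get $\mathcal R(x,\cdot)\to0$ in $L^1(B_R)$, uniformly in $x\in B_R$. Since
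\[
\partial_a\big(h(x,ay)/a\big)=\mathcal R(x,ay)/a^2,
\]
it follows that $h(x,ay)-ah(x,y)\to0$ in $L^1(B_R)$ for $a>0$. By convergence of the dilations, the identity holds on $X$ for $a\ge0$.

Next let $|\eta|=1$ and $x\in X$. On the line from $T\eta$ through $x$, let $y_T$ lie at distance $T$ beyond $x$. A subsequence of $T^{-1}y_T$ converges, as $T\to\infty$, to a point $\eta'$ with $|\eta'|=1$ and $d(\eta,\eta')=2$. The rays through $\eta$ and $\eta'$ form a line, so $\eta'=-\eta$ by Proposition~\ref{prop:uniq}. The function $d(\cdot,T\eta)+d(\cdot,y_T)$ is minimal at $x$. Since $d(z,y)=|y|-h(z,y/|y|)+O(1/|y|)$ for fixed $z$, the function $h(\cdot,\eta)+h(\cdot,-\eta)$ is maximal at $x$. As $x$ was arbitrary, this function is constant, and it vanishes at $o$. This proves the identity for $a<0$.

Finally, put $\xi=\nabla h(x,\cdot)=Y-U$, where $U=\nabla(d_x^2/2)$. Expanding the square gives $|\xi|^2=|x|^2+2\mathcal R(x,\cdot)$. The function $w=h(ax,\cdot)-ah(x,\cdot)$ tends to zero uniformly on bounded sets. Hence, up to terms tending to zero in $L^1$ on bounded sets, we have $\langle Y,\nabla w\rangle=0$ and
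\[
|\nabla w|^2=|\nabla h(ax,\cdot)|^2-a^2|\xi|^2-2a\langle\xi,\nabla w\rangle=2a\langle U,\nabla w\rangle .
\]
In normal coordinates $v$ at $x$, the last inner product is $v\cdot\partial_vw$. Its integral over a ball against $dv$ is $O(\sup|w|)$, by parts. As $dv$ is comparable to $d\vol$, this proves \eqref{g2}.
\end{proof}

\subsection*{The circle action}
Let $\gamma\in\cP$ be non-constant and $s<t<t'$. The function $a\mapsto d(\gamma_s,a\gamma_t)+d(a\gamma_t,\gamma_{t'})$ is minimal at $a=1$. Differentiating by means of Proposition~\ref{prop:cone}, we find that the second divided difference of $|\gamma_t|^2$ at $s,t,t'$ is $|\dot\gamma|^2$. So $|\gamma_t|^2-t^2|\dot\gamma|^2$ is affine in $t$. Therefore the map
\[
\Gamma(u_1,u_2)=u_1\gamma_{u_2/u_1}
\]
satisfies $h(\Gamma(u),\Gamma(u'))=B(u,u')$ for a non-negative symmetric bilinear form $B$ on $\RR^2$. The same is true for constant $\gamma$. In particular $d(\Gamma(u),\Gamma(u'))^2=B(u-u',u-u')$, so $\Gamma$ extends continuously to $\RR^2$. Its restriction to any affinely parametrized line belongs to $\cP$.

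Thus precomposition of $\Gamma$ with rotations is a continuous action of $S^1$ on $\cP$. With $u_\theta=(\cos\theta,\sin\theta)$, it preserves the function
\[
\cE(\gamma)=\av_\theta|\Gamma(u_\theta)|^2=\tfrac12\big(|\gamma_0|^2+|\dot\gamma|^2\big).
\]
For $X=\RR^n$ it is the flow of the harmonic oscillator.

\section{Upper bound on the volume}\label{sec:up}

In this section we prove that the phase space volume of the oscillator is asymptotically Euclidean.

\begin{proposition}\label{prop:vol}
For every $E>0$,
\[
\lim_{j\to\infty}\mu_j\big\{\tfrac12(|\gamma_0|^2+|\dot\gamma|^2)\le E\big\}=\frac{(2\pi E)^n}{n!}.
\]
\end{proposition}

We fix $E$ and put $\Sigma=\{\cE=E\}\subset\cP$.

\subsection*{Test functions}
Write $c_\theta=\cos\theta$ and $t_\theta=\tan\theta$. For $x\in X$, choose approximations in $M_j$, also denoted by $x$, and put
\[
\rho_x(\theta,\gamma)=|c_\theta|\,d(c_\theta^{-1}x,\gamma_{t_\theta}),\qquad\gamma\in P_j .
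\]
This is bounded on $\sd$-bounded sets. If $\gamma^j\to\gamma$ and $c_\theta\neq0$, it converges to $d(x,\Gamma(u_\theta))$. A \emph{test function of weight $m$} is a function
\[
\av_\theta\,e^{-im\theta}\phi(\rho_{x_1},\dots,\rho_{x_N}),
\]
with $\phi$ locally Lipschitz. It is defined on each $P_j$ and converges, uniformly on bounded sets, to a function on $\cP$. Rotation by $\theta$ multiplies the limit by $e^{im\theta}$. Since $d\theta=dt/\langle t\rangle^2$, test functions are $\sd$-Lipschitz on bounded sets, uniformly in $j$. In particular their differentials are uniformly bounded there.

The test function $\av_\theta\rho_o^2$ converges to $\cE$, and we denote it by $\cE$ also. On $P_j$ it is comparable to $|\gamma_0|^2+|\dot\gamma|^2$. We will pull back smooth forms from Euclidean spaces by finitely many test functions, without changing notation. Stokes' theorem holds for these Lipschitz pullbacks. We write $\xi$ for the generator of the circle action on the Euclidean space.

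Choose an $\varepsilon/2$-net $x_1,\dots,x_N$ in the ball of radius $3\sqrt E$ in $X$, which contains $\Gamma(u_\theta)$ whenever $\cE\le2E$. Put
\[
\chi_i=\frac{(\varepsilon-\rho_{x_i})_+}{\max\big(\varepsilon/2,\sum_k(\varepsilon-\rho_{x_k})_+\big)},\qquad
\psi_i=\tfrac12\big(|x_i|^2+\rho_o^2-\rho_{x_i}^2\big)=c_\theta^2\,h(c_\theta^{-1}x_i,\gamma_{t_\theta}).
\]
In the limit the $\chi_i$ are a partition of unity, evaluated at $\Gamma(u_\theta)$, and $\psi_i=h(x_i,\Gamma(u_\theta))$. Let $a_i=\av e^{-i\theta}\chi_i$ and $b_i=\av e^{-i\theta}\psi_i$. These have weight one, and so
\begin{equation}\label{Lam}
\Lambda_\varepsilon=2\sum_i\operatorname{Im}(\bar a_i\,db_i)
=2\av_{\theta,\theta'}\sin(\theta'-\theta)\sum_i\chi_i(\theta')\,d\psi_i(\theta)
\end{equation}
is the pullback of an invariant form on $\CC^{2N}$. On $\{\cE\le2E\}\subset\cP$,
\begin{equation}\label{moment}
\Lambda_\varepsilon(\xi)=2\sum_i\operatorname{Re}(\bar a_ib_i)
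=2\av_{\theta,\theta'}\cos(\theta'-\theta)B(u_{\theta'},u_\theta)+O(\varepsilon)=\cE+O(\varepsilon).
\end{equation}
In particular, finitely many test functions of weight one have no common zero on $\Sigma$.

\begin{lemma}\label{lem:cover}
Let $Z=(z_1,\dots,z_K)$ consist of test functions of weight one, with no common zero on a shell $\{|\cE-E|\le\eta\}\subset\cP$. Then the image of the shell under $(\cE,[Z])$ in $\RR\times\CP^{K-1}$ is covered by $C\delta^{1-2n}$ balls of radius $\delta$, for $\delta<1$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:dens}(a), bounded subsets of $P_j$ are covered by $C\delta^{-2n}$ balls of radius $\delta$, uniformly in $j$. Every element of $\cP$ is a limit of elements of $P_j$. So the image of the shell in $\RR\times\CC^K$ is covered by $C\delta^{-2n}$ balls. This image is invariant, and each orbit has length bounded below. A $\delta$-separated set in the quotient therefore lifts to a $c\delta$-separated set with $c/\delta$ times as many points.
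\end{proof}

By the lemma, a generic linear map $\CC^K\to\CC^n$ has no zero on $Z(\Sigma)$. We thus obtain $z=(z_1,\dots,z_n)$, of weight one, and $\eta_0\in(0,E/2)$, with $z\ne0$ on $\{|\cE-E|\le2\eta_0\}$. Fix $\eta\le\eta_0$ and let
\[
U_j=\big\{\gamma\in P_j:\big|\tfrac12(|\gamma_0|^2+|\dot\gamma|^2)-E\big|<\eta\big\}.
\]
This is diffeomorphic to $S^{2n-1}\times\RR$, and $|z|\ge c$ on it for large $j$. Let $\alpha=|z|^{-2}\sum\operatorname{Im}(\bar z_i\,dz_i)$. Then $\alpha(\xi)=1$, and $\alpha\wedge(d\alpha)^{n-1}$ is closed on $\CC^n\setminus0$, with integral $(2\pi)^n$ over the unit sphere.

\begin{lemma}\label{lem:deg}
For large $j$, the map $z/|z|:U_j\to S^{2n-1}$ has degree $\pm1$ on $H_{2n-1}$.
\end{lemma}

\begin{proof}
Both $X$ and $M_j$ have unique geodesic segments, depending continuously on their endpoints. So a continuous map from a compact polyhedron of dimension at most $2n$ to a bounded part of either space is approximated, within a uniform $o(1)$, by a continuous map to the other: triangulate finely, move the vertices, and fill in by geodesic coning. Nearby maps are homotopic along short segments. The same statements hold for $\cP=X\times X$ and $P_j=M_j\times M_j$.

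A map $S^k\to\Sigma$ with $k\le2n-2$ can thus be moved to $U_j$, filled there, moved back to $\{\cE>0\}$, and dilated into $\Sigma$. Hence $\Sigma$ is $(2n-2)$-connected. The bundle $S^{2n-1}\times_{S^1}\Sigma\to\CP^{n-1}$ therefore has a section. In other words, there is an equivariant map $\sigma:S^{2n-1}\to\Sigma$. Its composition with $z/|z|$ is an equivariant self-map of $S^{2n-1}$, which has degree one. Approximating $\sigma$ by a map into $U_j$, we factor a map of degree one through $U_j$.
\end{proof}

\subsection*{Approximation of the Liouville form}

\begin{lemma}\label{lem:approx}
For every $\delta>0$ there are finitely many test functions $Z'$ of weight one, a smooth invariant one-form $\Lambda$ in the variables $(\cE,z,Z')$, $z\neq0$, with $\Lambda(\xi)=\cE$ identically, and smooth functions $g_j$ on $P_j$, such that
\[
\limsup_{j\to\infty}\int_{U_j}|\Lambda-\lambda-dg_j|\,d\mu_j<\delta .
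\]
\end{lemma}

\begin{proof}
Take $\Lambda=\Lambda_\varepsilon+(\cE-\Lambda_\varepsilon(\xi))\alpha$. By \eqref{moment}, the second term has norm $O(\varepsilon)$ on $U_j$ for large $j$. Write $t=t_\theta$ and $t'=t_{\theta'}$. By \eqref{Lam},
\[
\Lambda_\varepsilon(J)=2\av_{\theta,\theta'}\sin(\theta'-\theta)\langle\Xi,c_\theta J(t)\rangle,\qquad
\Xi=\sum_i\chi_i(\theta')\,c_\theta\nabla h(c_\theta^{-1}x_i,\gamma_t).
\]
Here $|\Xi|\le C$, independently of $\varepsilon$. By H\"older's inequality, the norm of a covector of this shape is at most $2(\av|\Xi|^{q'})^{1/q'}$, where $q'$ is dual to $q$. We may therefore restrict the average to $\Omega=\{|c_\theta|,|c_{\theta'}|\ge\tau\}$, with an error $O(\tau^{1/q'})$.

On $\Omega$ we compare $\Xi$ with the bounded field $\Xi_0=c_{\theta'}\nabla h(\gamma_{t'},\gamma_t)$. Fix $\theta,\theta'$ with $t\ne t'$, and use $(x,y)=(\gamma_{t'},\gamma_t)$ as coordinates. The $\chi_i(\theta')$ depend only on $x$, their sum tends to $1$, and $\chi_i(\theta')\neq0$ implies $d(x_i,c_{\theta'}x)\le\varepsilon+o(1)$. Using \eqref{g2}, \eqref{g1} and \eqref{g2} in turn, we replace $c_\theta\nabla h(c_\theta^{-1}x_i,y)$ by $\nabla h(x_i,y)$, then by $\nabla h(c_{\theta'}x,y)$, and then by $\Xi_0$. With \eqref{liou} this gives
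\[
\limsup_j\int_{U_j}|\Xi-\Xi_0|\,d\mu_j\le C_{\theta,\theta'}\,\varepsilon^{1/2}.
\]
By bounded convergence, the error made in replacing $\Xi$ by $\Xi_0$ on $\Omega$ tends to zero in $L^1(U_j)$, as $j\to\infty$ and then $\varepsilon\to0$.

Now $\nabla h(\gamma_{t'},\gamma_t)=Y+(t'-t)\dot\gamma_t$, and the form $J\mapsto\langle\dot\gamma_t,J(t)\rangle$ equals $\lambda+t\,d(|\dot\gamma|^2/2)$. Since $c_\theta c_{\theta'}(t'-t)=\sin(\theta'-\theta)$,
\[
\langle\Xi_0,c_\theta J(t)\rangle=\sin(\theta'-\theta)\,\lambda(J)+\tfrac12\,d\big(c_\theta c_{\theta'}|\gamma_t|^2+t\sin(\theta'-\theta)|\dot\gamma|^2\big)(J).
\]
As $2\av\sin^2=1$, the resulting form is $(1+O(\tau))\lambda$ plus an exact form. Finally $|\lambda|\le C$ on $U_j$, because $\langle\dot\gamma_t,J(t)\rangle$ is affine in $t$. Choose $\tau$ small, and then $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vol}]
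Let $\chi$ be a smooth non-increasing function, equal to $1$ below $E-\eta/2$ and $0$ above $E+\eta/2$. Write $\chi$ also for $\chi(\cE)$ on $P_j$. For large $j$, the form $d\chi$ has compact support in $U_j$. With $P_j$ oriented by $\omega^n$,
\[
n!\int\chi\,d\mu_j=-\int d\chi\wedge\lambda\wedge\omega^{n-1}.
\]

\emph{Step 1: removing $\lambda$.} Suppose that $\Lambda_1,\dots,\Lambda_{k-1}$ have been chosen as in Lemma~\ref{lem:approx}, and let $\Omega_k=d\Lambda_1\wedge\dots\wedge d\Lambda_{k-1}\wedge\omega^{n-k}$. This form is closed. By \eqref{wedge}, for any one-form $\zeta$,
\[
|d\chi\wedge\zeta\wedge\Omega_k|\le C_k|\zeta|\,d\mu_j,
\]
with $C_k$ independent of $j$. Choose $\Lambda_k$ by Lemma~\ref{lem:approx}, with accuracy $\delta/C_k$. The term $dg_j$ contributes nothing, by Stokes' theorem. Thus $\int d\chi\wedge\lambda\wedge\Omega_k$ differs from $\int d\chi\wedge\Lambda_k\wedge\Omega_k$ by at most $\delta$ for large $j$. If $k<n$, the latter equals $\int d\chi\wedge\lambda\wedge\Omega_{k+1}$, by Stokes' theorem again. After $n$ steps,
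\begin{equation}\label{step1}
\limsup_j\Big|n!\int\chi\,d\mu_j+\int_{P_j}d\chi\wedge\Lambda_n\wedge d\Lambda_1\wedge\dots\wedge d\Lambda_{n-1}\Big|\le n\delta .
\end{equation}

\emph{Step 2: basic forms.} Let $Z$, with values in $\CC^K$, consist of $z$ and all the other functions of weight one used in the $\Lambda_k$. Call a form basic if it is pulled back from $\RR\times\CP^{K-1}$. Then $\Lambda_k=\cE\alpha+\beta_k$, where $\beta_k$ is invariant and $\beta_k(\xi)=0$. Replacing $Z$ by $Z/|Z|$ removes only one real variable, $|Z|$, which we retain as an invariant coordinate. So from now on we let $\Pi=(\cE,|Z|,[Z])$, and use the word basic for pullbacks by $\Pi$. Then $\beta_k$ and $d\alpha$ are basic. The proof of Lemma~\ref{lem:cover} applies equally to $\Pi$, which is the quotient map of the circle action.

We claim that $\int_{P_j}d\chi\wedge\beta\to0$ for each basic $(2n-1)$-form $\beta$. Over $\{|\cE-E|<3\eta/4\}$, the push-forwards $\Pi_*[P_j]$ are $2n$-dimensional currents without boundary. Their masses are bounded, by \eqref{wedge}. Any subsequential limit is a locally normal current supported in the image of the shell in $\cP$. By Lemma~\ref{lem:cover}, this image has zero $2n$-dimensional Hausdorff measure. Such a current vanishes \cite[4.1.20]{Fe}, and the claim follows.

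\emph{Step 3: the degree.} Since $d\chi$ is a multiple of $d\cE$, we may treat $\cE$ as a constant in the remaining factors of \eqref{step1}. Substitute $\Lambda_k=\cE\alpha+\beta_k$. In each term containing $\alpha$ and some $d\beta_k$, move the derivative from $\beta_k$ onto $\alpha$ by Stokes' theorem. All terms containing a $\beta_k$ are then basic, and tend to zero by Step 2. What remains is
\[
\int_{P_j}\cE^n\,d\chi\wedge\alpha\wedge(d\alpha)^{n-1}=\pm(2\pi)^n\int|\chi'(s)|s^n\,ds,
\]
by Stokes' theorem and Lemma~\ref{lem:deg}.

Since $\delta$ was arbitrary and $\int\chi\,d\mu_j\ge0$, we conclude that
\[
n!\int\chi\,d\mu_j\longrightarrow(2\pi)^n\int|\chi'(s)|s^n\,ds .
\]
Let $\nu$ be any subsequential limit of the distributions of $\frac12(|\gamma_0|^2+|\dot\gamma|^2)$ under $\mu_j$. Letting $\eta\to0$ gives $\nu([0,E])=(2\pi E)^n/n!$ whenever $E$ is not an atom of $\nu$. This determines $\nu$, and proves the proposition.
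\end{proof}

\section{Proofs of the rigidity theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The measures in Proposition~\ref{prop:vol} are at most $CE^n$, so their Laplace transforms converge. Integrating out the velocity, we get
\[
\int_{M_j}e^{-sr^2/2}\,d\vol\longrightarrow(2\pi/s)^{n/2},\qquad s>0.
\]
Hence the distribution of $r$ on $M_j$ converges to the Euclidean one. Since $F(s)=O(s^{-n-1})$ and $\vol B(o,r)\le Cr^n$, it follows that $\cV(R_j)\to1$. By Proposition~\ref{prop:mono}, $M$ is Euclidean.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Lemma~\ref{lem:heat} there are no cut points, and we may take $\kappa=(C_0/c_0)^2$. Then $\kappa^3<2$, and Theorem~\ref{thm:main}(i) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
By Lemma~\ref{lem:heat} there are no cut points, and $\Theta$ is bounded above and below. Case (a) is Theorem~\ref{thm:main}(ii). In case (c), the singular values of $d\exp_x$ are at least $1$ and have bounded product, so Theorem~\ref{thm:main}(iii) applies.

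In case (b) we may assume $n\ge5$. The link $N$ is connected, since $M$ is diffeomorphic to $\RR^n$. Geodesic segments in the cone which avoid the vertex are smooth limits of rescaled geodesics of $M$. Hence geodesics of $N$ minimize up to length $\pi$, and the Jacobian on the cone is bounded. For a segment sweeping out an angle $s<\pi$, this Jacobian is $\det A_N(s)/\sin^{n-2}s$, where $A_N$ is the normal Jacobi tensor in $N$ with $A_N(0)=0$, $A_N'(0)=I$. The order of vanishing of $\det A_N$ is the multiplicity of the conjugate point, so $A_N(\pi)=0$. Thus the cut locus of each point of $N$ is a single point at distance $\pi$. By the theorem of Berger, Kazdan, Weinstein and Yang \cite{Be,We,Ya}, such a manifold is the unit sphere. So $\cV(\infty)=1$. Proposition~\ref{prop:mono}, which did not use (i)--(iii), shows that $M$ is Euclidean.

Finally, let $M$ be a simply connected surface satisfying \eqref{EB}. We recall the classical argument that a cut point of $x$ produces a conjugate one. By Lemma~\ref{lem:heat}, a cut point is reached by two minimizers, and these bound a disc. The geodesic bisecting their angle at $x$ stays in the disc up to its cut point. A second minimizer to that point gives a smaller disc, with at most half the angle. Repeating this, we find a limiting minimizer near which $\exp_x$ is not injective. Its endpoints are conjugate, contrary to Lemma~\ref{lem:heat}. So there are no cut points, and (a) applies.
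\end{proof}

\section{The heat kernel on a M\"obius band}\label{sec:ex}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
Heat kernels multiply and squared distances add under products, so it suffices to treat $n=2$. Let $f$ be a smooth, positive, even, convex function with $f(s)=|s|/2$ for $|s|\ge1$. Let $M$ be the quotient of $(\RR^2,ds^2+f(s)^2d\varphi^2)$ by the group generated by $(s,\varphi)\mapsto(-s,\varphi+\pi)$. This is a complete non-flat M\"obius band of non-positive curvature. Put $\varrho=|s|$ and $K=\{\varrho\le4\}$.

The end $\{\varrho\ge1\}$ is isometric to the end of the cone $\RR^2/\pm1$. The heat kernel $H_0$ of that cone is a sum of two Gaussians, so it satisfies \eqref{EB}. For $\varrho(x),\varrho(y)\ge4$, distances in $M$ and in the cone agree. Indeed, the shortest segment in the cone stays in the end, and has length at most $(\varrho(x)^2+\varrho(y)^2)^{1/2}<\varrho(x)+\varrho(y)-2$.

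It is enough to prove \eqref{EB} for $x\in K$. For $x,y\notin K$, the strong Markov property writes $H(t,x,y)$ as the Dirichlet kernel of $M\setminus K$ plus an integral of the values of $H(\cdot,\cdot,y)$ on $\partial K$. The same formula holds for $H_0$, with the same Dirichlet kernel and hitting distribution. So comparability on $\partial K$ implies comparability outside $K$.

Let $x\in K$ and $d=d(x,y)=\varrho(y)+O(1)$. The surface has bounded geometry and is roughly isometric to $\RR^2$. By \cite{CS} it satisfies the parabolic Harnack inequality, so
\begin{equation}\label{ondiag}
c/t\le H(t,x,y)\le C/t\qquad\text{for $t\ge1$ and $d$ bounded}.
\end{equation}

\subsection*{Lower bound}
The curvature is bounded and compactly supported. Laplacian comparison therefore gives $A$, independent of $x\in K$, such that $-\Delta d\le1/d+A/d^2$ weakly on $\{d\ge A\}$. There the function $w=G(t,d)(1+A/d)$ satisfies
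\[
(\partial_t+\Delta)w\le G\cdot\Big(-\frac A{dt}-\frac A{d^3}+\frac{A(1+A/d)}{2dt}+\frac{A^2}{d^4}\Big)\le0 .
\]
On $\{d\le A\}$ we have $H\ge cG$. For $t\ge1$ this is \eqref{ondiag}, and for $t\le1$ it follows from the Cheeger--Yau comparison \cite{CY} with a hyperbolic plane. The maximum principle gives $H\ge cG$ everywhere.

\subsection*{Upper bound for $t\le1+\varrho(y)$}
On the universal cover the heat kernel is at most $G$, by the comparison theorem for non-positive curvature \cite{DGM}. With $a=f(0)$, the length element is at least $(1-a^2/f^2)^{1/2}|ds|+a|d\varphi|$. So a lift of $x$ whose angle differs by $\varphi$ from that of a fixed lift of $y$ is at distance at least $d-C+a|\varphi|$ from it. Thus at most $C(1+k)$ lifts lie within distance $d+k$. Summing over lifts, and using $t\le C(1+d)$,
\[
H(t,x,y)\le C\,G(t,d)\sum_{k\ge0}(1+k)e^{-k(2d+k)/4t}\le C\,G(t,d).
\]

\subsection*{Upper bound for $t\ge1+\varrho(y)$}
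For $\varrho(y)\le5$, use \eqref{ondiag}. The function $G(t+1,\varrho(y))$ solves the heat equation on $\{\varrho\ge5\}$. By the cases already proved, a multiple of it dominates $H$ on $\{\varrho=5\}$ for all $t$, and hence on the whole region. For $t\ge1+\varrho(y)$ it is comparable to $G(t,d)$.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{question}
Does Theorem~\ref{thm:main} hold for all $n$ and all $\kappa$?
\end{question}

Our proof needs only the conclusion of Lemma~\ref{lem:Lp}. For $n\ge5$ and large $\kappa$, that conclusion does not follow from \eqref{Ainf} along a single geodesic. One would have to use transverse geodesics as well.

\begin{question}
Can a non-flat metric on $\RR^n$, $n\ge3$, satisfy \eqref{EB}? Can it be asymptotically Euclidean?
\end{question}

An asymptotically Euclidean example would need $C_0\ge2c_0$. It would have conjugate points, but never on a minimizing geodesic.

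\begin{question}
What is the least ratio $C_0/c_0$ for a non-Euclidean manifold?
\end{question}

The infimum is finite by Theorem~\ref{thm:ex}. It is at least $2^{1/6}$ in every dimension, and at least $2$ for $n\le4$.

\end{document}
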